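\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathcal N}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tM}{\widetilde M}
\newcommand{\hh}{\tilde h}

\begin{document}
\title{Only tori among cohomology tori\\ admit Anosov diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If a closed $n$-manifold $M$ with the integral cohomology ring of $T^n$ carries an Anosov diffeomorphism $f$, then $\Omega(f)=M$; moreover $f$ is topologically conjugate to a hyperbolic automorphism of $T^n$. Nothing is assumed about the homotopy groups of $M$.

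The connected sum of two infranilmanifolds carries no Anosov diffeomorphism, transitive or not.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Results, motivation and plan of the proofs}

Smale \cite{Sm} asked which closed manifolds carry Anosov diffeomorphisms, and he raised the following problem about their non-wandering sets.

\medskip
{\bf Conjecture:} {\it Every Anosov diffeomorphism $f$ of a closed connected manifold $M$ is transitive, that is, $\Omega(f)=M$.}
\medskip

The analogous statement for flows is false: Franks and Williams \cite{FW} glued an attractor to a repeller and obtained an Anosov flow. Ding, Pan, Wang and Yao \cite{DPWY} showed by homological arguments that this cannot be imitated for diffeomorphisms with oriented attractors derived from expanding maps. We also use homology, but we place the hypothesis on the manifold and allow arbitrary basic sets.

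The conjecture is known in codimension one (Newhouse \cite{Ne}), under pinching conditions (Brin \cite{Br}), and on infranilmanifolds (Franks \cite{Fr1}, Manning \cite{Ma}). On a number of other manifolds Anosov diffeomorphisms have been excluded altogether; see Hirsch \cite{Hi}, Gogolev and Rodriguez Hertz \cite{GR}, Gogolev and Lafont \cite{GL}, and Neofytidis \cite{Neo}. Several of these exclusions apply only to transitive maps.

The Franks--Manning theorem assumes that the manifold is a torus or an infranilmanifold. Our main result says that, for tori, the cohomology ring is enough.

\begin{theorem}\label{main1}
Let $M$ be a closed connected $n$-manifold with $H^*(M;\ZZ)\cong H^*(T^n;\ZZ)$ as graded rings. Then every Anosov diffeomorphism $f$ of $M$ is topologically conjugate to a hyperbolic automorphism of $T^n$. In particular $\Omega(f)=M$.
\end{theorem}

It follows from a rational statement. Since toral automorphisms satisfy its hypotheses, this statement characterizes them by their action on cohomology.

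\begin{theorem}\label{main2}
Let $f:M\to M$ be an Anosov diffeomorphism with orientable unstable bundle. Suppose that $H^*(M;\QQ)$ is a free module over the exterior algebra $\bigwedge H^1(M;\QQ)$, and that all eigenvalues of $f^*$ on
$$B=H^*(M;\QQ)\big/\big(H^1(M;\QQ)\cup H^*(M;\QQ)\big)$$
have modulus one. Then $f$ is topologically conjugate to a hyperbolic toral automorphism.
\end{theorem}

\begin{cor}\label{cor}
Let $M$ be a closed connected manifold with the rational cohomology ring of $T^d\times F$, where $H^*(F;\QQ)$ is generated by classes of pairwise distinct degrees $\ge2$. If $M$ carries an Anosov diffeomorphism $f$ with orientable unstable bundle, then $M$ is homeomorphic to $T^d$ and $\Omega(f)=M$.
\end{cor}

A natural place to look for a counterexample to the conjecture is a connected sum, with an attractor in one summand and a repeller in the other. Franks and Robinson \cite{FR} built a quasi-Anosov diffeomorphism of $T^3\# T^3$ in this way. We show that no choice of basic sets makes such a map Anosov, in any dimension.

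\begin{theorem}\label{main3}
(a) Let $N_1$ be an infranilmanifold. Let $N_2$ be an infranilmanifold, or a closed aspherical manifold with ${\rm Out}(\pi_1N_2)$ finite, of the same dimension $n\ge 2$. Then $N_1\# N_2$ carries no Anosov diffeomorphism.

(b) A connected sum of $k\ge2$ nilmanifolds of dimension $n\ge2$ carries no Anosov diffeomorphism with orientable unstable bundle.
\end{theorem}

The conjecture itself is not settled here. The method also stops short of the following case, because \S2 uses Fourier analysis on an abelian group.

\begin{question}
Suppose that a map from $M$ to a nilmanifold induces an isomorphism on integral homology. Is every Anosov diffeomorphism of $M$ transitive?
\end{question}

The proofs of Franks and Manning rest on the fact that, on a torus, each Nielsen class of periodic points has index $\pm1$. On a cohomology torus the Lefschetz formula gives only the total number of periodic points. A priori some classes could be empty and others exponentially large, as would happen if one fiber of a map to the torus contained an extra attractor. The next result, which is of independent interest, excludes this.

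Let $\widehat M$ be the maximal free abelian cover of $M$, with deck group $\ZZ^d$. Let $\hat f$ be a lift of $f$, and $A$ the induced automorphism of $\ZZ^d$. If $x\in\Fix f^m$ has the lift $\hat x$, then $\gamma\hat f^m(\hat x)=\hat x$ for a unique $\gamma\in\ZZ^d$. The image of $\gamma$ in $C_m=\ZZ^d/(I-A^m)\ZZ^d$ does not depend on $\hat x$. We call it the {\it abelian class} of $x$.

\begin{theorem}\label{sieve}
Suppose that $H^*(M;\QQ)$ is free over $\bigwedge H^1(M;\QQ)$. Then there is a constant $C=C(M)$ with the following property. If $f:M\to M$ is Anosov with orientable unstable bundle and $\det(I-A^m)\ne0$, then each abelian class contains at most
$$C\,\frac{\#\Fix f^m}{|\det(I-A^m)|}$$
fixed points of $f^m$.
\end{theorem}

Theorem \ref{sieve} is proved in \S2. Twisted cohomology vanishes for all nontrivial characters near the trivial one (Lemma \ref{vanish}). So the function counting the points in each class has a gap in its Fourier spectrum, of a size independent of $m$. This function is non-negative because $f$ is Anosov, and a non-negative function with such a gap is bounded by a multiple of its mean. The vanishing is a known phenomenon (see \cite{Fa}, \cite{Li}), and the positivity argument is that of the large sieve \cite{Mo}.

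Theorems \ref{main1}--\ref{main3} are proved in \S3 as follows. Let $h$ be Franks' semiconjugacy from $f$ to a hyperbolic affine map. If $h$ collapses a continuum in an unstable leaf, then some fibers of $h$ contain exponentially many periodic points (Lemma \ref{many}). Counting periodic points in a fiber of $h$ is also the strategy of \cite{GL}. If $h$ collapses no such continuum, then stable holonomy is globally defined and $f$ has global product structure (Lemma \ref{gps}). With Theorem \ref{sieve} this leads to Theorems \ref{main1} and \ref{main2}.

For a connected sum, finitely many periodic fibers may be large, since they contain the dynamics of the other summands. A dimension argument shows that the basic set which maps onto the model is nevertheless both an attractor and a repeller (Lemma \ref{light}). Then the universal cover is Euclidean, which is impossible.

\subsection{Definitions related to Anosov diffeomorphisms}\label{defs}

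Throughout, $M$ is a closed connected smooth manifold. A diffeomorphism $f$ is {\it Anosov} if there are an invariant splitting $TM=E^u\oplus E^s$ with $u=\dim E^u\ge1$ and $s=\dim E^s\ge 1$, a metric, and $\lambda>1$, such that $Df$ expands $E^u$ and $Df^{-1}$ expands $E^s$ by at least $\lambda$. The leaves $W^u(x)$ and $W^s(x)$ are homeomorphic to $\RR^u$ and $\RR^s$. They carry their leaf topologies and leaf distances $d^u$, $d^s$.

We use the same notation in the universal cover $\tM$. Since the leaves are simply connected, a nontrivial deck transformation preserves no leaf. We say that $f$ has {\it global product structure} if in $\tM$ every unstable leaf meets every stable leaf exactly once.

The following facts are classical \cite{Sm}, \cite{Bo}, \cite{KH}.

\begin{theorem}\label{facts}
After $f$ is replaced by an iterate, the following hold for it and for all its further iterates.

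(a) $\Omega(f)$ is a finite disjoint union of mixing basic sets. Each basic set $\Lambda$ has local product structure and dense periodic points, and $W^u(x)\cap\Lambda$ is dense in $\Lambda$ for $x\in\Lambda$. The sets $W^s(\Lambda)=\bigcup_{x\in\Lambda}W^s(x)$ partition $M$, and so do the sets $W^u(\Lambda)$.

(b) The relation $\Lambda\succeq\Lambda'$, defined by $W^u(\Lambda)\cap W^s(\Lambda')\neq\emptyset$, is a partial order. The closure of $W^s(\Lambda')$ lies in $\bigcup_{\Lambda\succeq\Lambda'}W^s(\Lambda)$.

(c) (Specification) For each $\Lambda$ and $\epsilon>0$ there is $p$ with the following property. Given $x,z\in\Lambda$ and $m\ge0$, there is $y\in\Lambda\cap\Fix f^{m+2p}$ with $d(f^jy,f^jx)<\epsilon$ for $0\le j\le m$ and $d(f^{m+p}y,z)<\epsilon$.

(d) Let $\beta=e^{h_{\rm top}(f)}$. Then $\beta>1$, and $\#\Fix f^m/\beta^m$ lies between two positive constants for all large $m$.
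\end{theorem}

Let $\Gamma=\pi_1(M)$, and let $G$ be the group of all lifts to $\tM$ of all iterates of $f$. A lift of $f^m$ has {\it degree} $m$. Write $G^{(m)}$ for the subgroup of elements whose degree is divisible by $m$. For $x\in\Fix f^m$, let $g_x$ be the element of degree $m$ that fixes a chosen lift of $x$. It is well defined up to conjugation by $\Gamma$. Let $o,w:G\to\{\pm1\}$ record the action on the orientations of $E^u$ over $\tM$ and of $\tM$, respectively.

An {\it infranilmanifold} is a closed manifold $N=\Pi\backslash\NN$. Here $\NN$ is a simply connected nilpotent Lie group with a left invariant metric, $\Pi$ is a discrete torsion-free group of affine isometries, and $\Pi\cap\NN$ has finite index in $\Pi$. It is a {\it nilmanifold} if $\Pi\subset\NN$. Every automorphism of $\Pi$ is conjugation by an affine map $\tilde a$ of $\NN$, which descends to $a:N\to N$. Let $A$ be the linear part of $\tilde a$, acting on the Lie algebra. We use the following standard facts (see \cite{De}).

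On the nilmanifold $(\Pi\cap\NN)\backslash\NN$, and on each invariant finite cover of it, the map induced by $\tilde a^m$ has Lefschetz number $\det(I-A^m)$. Suppose that no eigenvalue of $A$ is a root of unity. Then each lift of $a^m$, $m\ge1$, has exactly one fixed point, which is nondegenerate. So $b\mapsto g_b$ is a bijection from $\Fix a^m$ to the $\Pi$-conjugacy classes of lifts of $a^m$, and
\begin{equation}\label{lower}
\#\Fix a^m\ \ge\ |\det(I-A^m)|\,/\,[\Pi:\Pi\cap\NN].
\end{equation}
We call $a$ {\it hyperbolic} if $A$ has no eigenvalue of modulus one. Then $a$ is a mixing Anosov diffeomorphism with global product structure.

\section{Counting periodic points}

\subsection{Twisted Lefschetz numbers}

Let $V$ be a finite dimensional complex representation of $G^{(m)}$ with finite image. All elements of degree $m$ act in the same way on $H_*(M;V)$. Let $L(f^m;V)$ be the alternating sum of the traces of this action. The Lefschetz formula with local coefficients (see \cite{Ji}) expresses $L(f^m;V)$ as the sum of ${\rm ind}(x)\tr(g_x|V)$ over the fixed points. For an Anosov map ${\rm ind}(x)=(-1)^uo(g_x)$. Hence
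\begin{equation}\label{lef}
L(f^m;V)=(-1)^u\sum_{x\in\Fix f^m}o(g_x)\,\tr(g_x|V).
\end{equation}
If $E^u$ is orientable, then $o(g_x)$ is the same for all $x\in\Fix f^m$.

For an invertible matrix $A$, let $\mm(A)$ be the product of $\max(1,|\sigma|)$ over its eigenvalues $\sigma$. The next lemma is the device by which Manning \cite{Ma} obtains hyperbolicity.

\begin{lemma}\label{rec}
(a) If no eigenvalue of $A$ is a root of unity, then
$$\limsup_{m\to\infty}|\det(I-A^m)|/\mm(A)^m>0.$$

(b) If each of finitely many matrices $A_i$ has an eigenvalue of modulus one, then $|\det(I-A_i^m)|/\mm(A_i)^m\to0$ for all $i$ along a common sequence $m\to\infty$.
\end{lemma}

\begin{proof}
We have $|\det(I-A^m)|/\mm(A)^m=(1+o(1))\prod_{|\sigma|=1}|1-\sigma^m|$. Choose $m_j\to\infty$ with $\sigma^{m_j}\to1$ for all the eigenvalues of modulus one that occur. The sequence $m_j$ gives (b), and the sequence $m_j+1$ gives (a).
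\end{proof}

\subsection{Cohomology near the trivial character}

Let $\mathbb T={\rm Hom}(\ZZ^d,S^1)$, where $\ZZ^d=H_1(M;\ZZ)/{\rm torsion}$. Each $\chi\in\mathbb T$ defines a local system $\CC_\chi$ on $M$.

\begin{lemma}\label{vanish}
If $H^*(M;\QQ)$ is free over $\bigwedge H^1(M;\QQ)$, then there is a neighborhood $U$ of $1$ in $\mathbb T$ such that $H_*(M;\CC_\chi)=0$ for all $\chi\in U\setminus\{1\}$.
\end{lemma}

\begin{proof}
Homology with coefficients in $\CC_\chi$ is dual to cohomology with coefficients in $\CC_{\bar\chi}$, so we work with cohomology. For a character near $1$ it is computed by the differential $d+it\alpha\wedge$, where $\alpha$ is a real harmonic $1$-form of norm one and $t\ge0$ is small.

Suppose the lemma is false. By Hodge theory there are $t_j\to0$ with $t_j>0$, harmonic forms $\alpha_j\to\alpha$ of norm one, and complex forms $\omega_j$ of $L^2$-norm one, such that
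$$d\omega_j=-it_j\,\alpha_j\wedge\omega_j,\qquad d^*\omega_j=it_j\,(\alpha_j\wedge)^*\omega_j .$$
The $\omega_j$ are bounded in the Sobolev space $W^{1,2}$. So a subsequence converges in $L^2$ to a harmonic form $\omega$ of norm one.

Let $\theta$ be any harmonic form. Pairing the two equations with $\theta$ and dividing by $t_j$ gives $\langle\alpha_j\wedge\omega_j,\theta\rangle=0$ and $\langle\omega_j,\alpha_j\wedge\theta\rangle=0$. In the limit,
$$[\alpha]\cup[\omega]=0,\qquad \langle\omega,\alpha\wedge\theta\rangle=0\ \text{ for all harmonic }\theta.$$
Multiplication by a nonzero element of degree one is exact on a free module over an exterior algebra. Hence $[\omega]=[\alpha\wedge\theta]$ for some harmonic $\theta$. Since $\omega$ is orthogonal to exact forms, $\|\omega\|^2=\langle\omega,\alpha\wedge\theta\rangle=0$, a contradiction.
\end{proof}

\subsection{No abelian class is much larger than the average}

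\noindent{\bf Proof of Theorem \ref{sieve}.}
Take $U$ from Lemma \ref{vanish}. Choose a smooth function $\psi\ge0$ on $\mathbb T$ of integral one, supported in a neighborhood $U_0$ of $1$ with $U_0U_0^{-1}\subset U$. Put
$$\kappa(\gamma)=\Big|\int_{\mathbb T}\psi(\chi)\chi(\gamma)\,d\chi\Big|^2,\qquad \gamma\in\ZZ^d .$$
Then $\kappa\ge0$, $\kappa(0)=1$, and $\kappa$ is summable. Its Fourier transform is
$$\hat\kappa(\chi)=\sum_\gamma\kappa(\gamma)\bar\chi(\gamma)=\int_{\mathbb T}\psi(\chi\chi')\psi(\chi')\,d\chi',$$
which vanishes outside $U$. Set $C=\hat\kappa(1)$. This constant depends only on $M$.

Now fix $f$ and $m$. The group $C_m$ has order $|\det(I-A^m)|$. Let $\nu(c)$ be the number of fixed points of $f^m$ in the abelian class $c$. For a character $\chi$ of $C_m$ put $\hat\nu(\chi)=\sum_c\nu(c)\chi(c)$.

Such a $\chi$ is an element of $\mathbb T$ with $\chi\circ A^m=\chi$. So $\CC_\chi$ becomes a representation of $G^{(m)}$ if we let a lift of $\hat f^m$ act trivially. By (\ref{lef}) and the orientability of $E^u$,
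$$\hat\nu(\chi)=\pm L(f^m;\CC_\chi).$$
Thus $\hat\nu(\chi)=0$ for $\chi\in U\setminus\{1\}$, and therefore $\hat\nu(\chi)\hat\kappa(\chi)=0$ for every $\chi\ne1$. Since $\nu$ and $\kappa$ are non-negative, Fourier inversion on $C_m$ gives
$$\nu(c)\le\sum_{\gamma\in\ZZ^d}\kappa(\gamma)\,\nu(c+\gamma)
=\frac1{|C_m|}\sum_\chi\hat\nu(\chi)\,\bar\chi(c)\,\hat\kappa(\chi)
=C\,\frac{\#\Fix f^m}{|C_m|}.\eqno\Box$$

\section{Proof of the main theorems}

\subsection{Franks' semiconjugacy and its fibers}

\begin{theorem}[Franks \cite{Fr2}]\label{franks}
Let $a$ be a hyperbolic affine diffeomorphism of an infranilmanifold $N=\Pi\backslash\NN$ of positive dimension. Let $\rho$ be a homomorphism from $G$ to the affine group of $\NN$ which maps $\Gamma$ onto $\Pi$ and a lift $\tilde f$ of $f$ to a lift $\tilde a$ of $a$. Then there is a continuous map $\hh:\tM\to\NN$ with $\hh\circ g=\rho(g)\circ\hh$ for all $g\in G$.
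\end{theorem}

Indeed, for any continuous $\Gamma$-equivariant map $h_0:\tM\to\NN$, the point $\hh(x)$ is the unique point whose $\tilde a$-orbit stays at bounded distance from the sequence $h_0(\tilde f^jx)$.

The map $\hh$ is uniformly continuous. It therefore sends stable leaves into stable leaves and unstable leaves into unstable leaves. It descends to $h:M\to N$ with $hf=ah$. For $b\in\Fix a^m$ put
$$n_m(b)=\#\big(\Fix f^m\cap h^{-1}(b)\big).$$
A point $x\in\Fix f^m$ lies over $b$ if and only if $\rho(g_x)$ is $\Pi$-conjugate to $g_b$.

In this subsection and the next we fix such an $h$ and assume that Theorem \ref{facts} applies to $f$.

\begin{definition}
A {\it null continuum} is a compact connected subset of an unstable leaf, with more than one point, on which $h$ is constant. We call $h$ {\it light} if neither $f$ nor $f^{-1}$ has a null continuum.
\end{definition}

\begin{lemma}\label{baire}
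If there is a null continuum $K$, then some basic set $\Lambda$ contains one. If $K\subset W^s(\Lambda)$, we may take this $\Lambda$.
\end{lemma}

\begin{proof}
For small $\epsilon$, let $W^s_\epsilon(\Lambda)$ be the compact union of the closed local stable discs through points of $\Lambda$. The countably many closed sets $f^{-j}W^s_\epsilon(\Lambda)$ cover $K$. By Baire's theorem one of them has interior in $K$, and so it contains a nondegenerate subcontinuum of $K$. After applying $f^j$ and shrinking, we may assume that $K$ is small and lies in $W^s_\epsilon(\Lambda)$.

Choose $x\in\Lambda$ whose local stable disc meets $K$, and slide $K$ along local stable leaves into $W^u_{\rm loc}(x)$. The image $K'$ is a nondegenerate continuum. It lies in $\Lambda$ by local product structure. Its image under $h$ lies in one local stable leaf and in one local unstable leaf of $a$, so it is a point.
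\end{proof}

\begin{lemma}\label{many}
Suppose that a basic set $\Lambda$ contains a null continuum, and let $O\subset N$ be an open set meeting $h(\Lambda)$. Then $n_m(b)$ is unbounded as $m$ varies and $b$ ranges over the points of $\Fix a^m$ whose orbits meet $O$.
\end{lemma}

\begin{proof}
Let $L$ be a Lipschitz constant of $f$ along the leaves. Choose $\epsilon_0<1$ so small that $d\ge d^u/2$ whenever $d^u\le L\epsilon_0$. Let $K\subset\Lambda$ be a null continuum of diameter at most $\epsilon_0$.

The continuum $f^mK$ has diameter at least $\lambda^m\operatorname{diam}K$ in its leaf. So there are at least $c\lambda^m$ points $x_i\in K$ whose images $f^mx_i$ are at pairwise leaf distance at least $1$, where $c>0$ is independent of $m$. Given two of these points, consider the first time at which their leaf distance exceeds $\epsilon_0$. At that time their distance in $M$ exceeds $\epsilon_0/2$.

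Fix $z\in\Lambda$ with $h(z)\in O$. Choose $\epsilon<\epsilon_0/4$ so that $h$ maps the $\epsilon$-ball about $z$ into $O$, and so that points within $\epsilon$ have images within a third of an expansivity constant of $a$. Apply Theorem \ref{facts}(c) to $x_i$ and $z$. We obtain pairwise distinct points $y_i\in\Fix f^{m+2p}$.

Cover $M$ by finitely many sets of diameter less than $\epsilon$ for the metric $\max_{0\le j\le2p}d(f^j\cdot,f^j\cdot)$. The number of sets does not depend on $m$. Hence for at least $c'\lambda^m$ indices $i$ the points $f^my_i$ lie in one of them.

For two such indices, the $a$-orbits of $h(y_i)$ and $h(y_{i'})$ stay within the expansivity constant for a whole period. For $0\le j\le m$ this holds because $h(f^jx_i)=h(f^jx_{i'})$, and for $m\le j\le m+2p$ it holds by the choice of the indices. So all these $y_i$ have the same image $b$. The orbit of $b$ meets $O$, and $n_{m+2p}(b)\ge c'\lambda^m$.
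\end{proof}

\begin{lemma}\label{light}
The map $h$ is light in each of the following cases.

(a) The numbers $n_m(b)$ are bounded independently of $m$ and $b$.

(b) We have $u,s\ge2$, and there is a finite $a$-invariant set $F\subset N$ such that $n_m(b)=1$ for all $m\ge1$ and all $b\in\Fix a^m\setminus F$.
\end{lemma}

\begin{proof}
Both hypotheses are symmetric in $f$ and $f^{-1}$. Case (a) follows from Lemmas \ref{baire} and \ref{many}. Assume (b).

\medskip
{\it Step 1: one basic set $\Lambda$ maps onto $N$, and all the others map into $F$.}
The closed set $h(\Omega(f))$ contains all periodic points of $a$ outside $F$, so it equals $N$. Hence some $h(\Lambda)$ has interior. It is closed and invariant, so $h(\Lambda)=N$.

Suppose that another basic set $\Lambda'$ is not mapped into $F$. Then it contains a periodic point whose image $b$ is not in $F$. Let $r$ be the period of $b$. The set $\Lambda\cap h^{-1}(b)$ is nonempty, compact and $f^r$-invariant, so it contains a recurrent point of $f^r$. By the closing lemma, a long segment of its orbit is shadowed by a periodic point of $\Lambda$. By the expansivity of $a$, this periodic point also lies over $b$. Thus $n_m(b)\ge2$ for some $m$, a contradiction.

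\medskip
{\it Step 2: $W^s(\Lambda)$ contains no null continuum.}
This follows from Lemmas \ref{baire} and \ref{many} with $O=N\setminus F$.

\medskip
{\it Step 3: no other basic set lies below $\Lambda$.}
Let $x\in\Lambda$. Put $W=W^u(x)\cong\RR^u$ and $X=W\cap W^s(\Lambda)$. By Theorem \ref{facts}(b), $X$ is closed in $W$. Suppose that $W\setminus X$ has a component $D$.

Identify $W$ with a lift in $\tM$. Then $\hh(W)$ lies in a single unstable leaf of $\NN$. By Step 1, $\hh(D)$ lies in the union of the countably many stable leaves through the preimage of $F$. So $\hh(D)$ is countable and connected, and hence it is a point.

It follows that $h$ is constant on the frontier $\partial D\subset X$. By Step 2, the closed set $\partial D$ contains no nondegenerate continuum, so it has dimension at most $0$. Since $u\ge2$, it has empty interior and does not separate $\RR^u$ \cite[Theorems IV 3 and IV 4]{HW}. Therefore $D=W\setminus\partial D$ is dense in $W$, and $h$ is constant on $W$. But $W\cap\Lambda$ is dense in $\Lambda$ and $h(\Lambda)=N$, a contradiction. Thus $W^u(\Lambda)\subset W^s(\Lambda)$.

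\medskip
The same argument for $f^{-1}$ shows that no other basic set lies above $\Lambda$. By Theorem \ref{facts}(b), $W^s(\Lambda)$ is open and closed, so it is all of $M$. Likewise $W^u(\Lambda)=M$. Now Step 2 and its analogue for $f^{-1}$ say that $h$ is light.
\end{proof}

\subsection{Light semiconjugacies and global product structure}

\begin{lemma}\label{gps}
If $h$ is light, then $f$ has global product structure and $\tM$ is homeomorphic to $\RR^n$. If moreover $N$ is a torus, there is a constant $C$ such that in $\tM$
$$d^u(x,z)\le C(d(x,z)+1)\quad\text{for all } z\in W^u(x),$$
and similarly for stable leaves.
\end{lemma}

\begin{proof}
{\it Step 1: there is $\eta>0$ such that every unstable path whose image under $\hh$ has diameter less than $\eta$ has $d^u$-diameter less than $1$.}
Otherwise there are unstable paths which join the center of a leaf ball of small fixed radius to its boundary, inside that ball, and whose images have diameters tending to $0$. After applying deck transformations, a subsequence converges in the Hausdorff metric. The limit is a null continuum.

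\medskip
{\it Step 2: rectangles exist.}
Let $\tau$ be an unstable path and $\delta$ a stable path in $\tM$, both defined on $[0,1]$, with $\tau(0)=\delta(0)$. A {\it rectangle} is a continuous map $H(r,t)$ with $H(\cdot,0)=\tau$ and $H(0,\cdot)=\delta$, such that each $H(\cdot,t)$ is an unstable path and each $H(r,\cdot)$ is a stable path.

For every $R$ there is $\epsilon>0$ such that, if two points are at stable distance less than $\epsilon$, the stable holonomy between their unstable leaves is defined on the ball of radius $R$. So $H$ is defined for small $t$, and it extends to all $t\in[0,1]$ provided that the diameters of the paths $H(\cdot,t)$ stay bounded.

Let $\Phi(r,t)$ be the point of $\NN$ where the stable leaf of $\hh\tau(r)$ meets the unstable leaf of $\hh\delta(t)$. The map $\Phi$ is continuous on $[0,1]^2$, and $\hh\circ H=\Phi$ wherever $H$ is defined. Divide $[0,1]$ into $l$ intervals $J$ such that every $\Phi(J\times\{t\})$ has diameter less than $\eta$. By Step 1, every $H(\cdot,t)$ has diameter at most $l$. Hence $H$ is defined on $[0,1]^2$.

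If $N$ is a torus, then $\Phi(\cdot,t)$ is a translate of $\hh\tau$. In that case a single $l=l_0$ works for all $\delta$ and for all $\tau$ of length at most $1$, parametrized at constant speed.

\medskip
{\it Step 3: global product structure.}
This step is classical (compare \cite{Fr1}, \cite{Br}). Fix $y\in\tM$ and let
$$Y=\{(x,z):x\in\tM,\ z\in W^u(x)\cap W^s(y)\}.$$
For $(x,z)\in Y$, holonomy along a path from $x$ to $z$ in $W^u(x)$ gives a continuous map $x'\mapsto z(x')\in W^u(x')\cap W^s(y)$ near $x$. Its germ does not depend on the path, because $W^u(x)$ is simply connected. The graphs of these maps define a Hausdorff topology on $Y$, for which the projection $Y\to\tM$ is a local homeomorphism. The space $Y$ is path connected, since $(x,z)$ is joined to $(z,z)$ and $(z,z)$ is joined to $(y,y)$.

Unstable paths lift to $Y$ by keeping $z$ fixed, and stable paths lift by Step 2. Consider a local product box and a point of $Y$ over it. Lifting paths gives a section through this point, first over a stable plaque, which is simply connected, and then over the box. So $Y\to\tM$ is a covering, and hence a homeomorphism.

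This proves global product structure. The two projections along leaves identify $\tM$ with $W^u(y)\times W^s(y)\cong\RR^n$.

\medskip
{\it Step 4: the estimate.}
Let $N$ be a torus and $z\in W^u(x)$. Join $x$ to $z$ by a chain of at most $C'(d(x,z)+1)$ stable and unstable paths of length at most $1$. Project this chain to $W^u(x)$ along stable leaves. A stable path projects to a point. An unstable path projects to the opposite side of a rectangle, which has diameter at most $l_0$. Hence $d^u(x,z)\le l_0C'(d(x,z)+1)$. For stable leaves use $f^{-1}$.
\end{proof}

\subsection{An Anosov diffeomorphism of a cohomology torus is linear}

\noindent{\bf Proof of Theorem \ref{main2}.}
Let $A$ be the action of $f$ on $\ZZ^d=H_1(M;\ZZ)/{\rm torsion}$. We show that $A$ is hyperbolic, and that every map $\hh:\tM\to\RR^d$ as in Theorem \ref{franks}, for the projection $\rho:\Gamma\to\ZZ^d$, is a homeomorphism. For both claims we may replace $f$ by an iterate. So assume that Theorem \ref{facts} applies.

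Filter $H^*(M;\QQ)$ by the powers of the ideal generated by $H^1$. By freeness the associated graded module is $\bigwedge H^1\otimes B$, compatibly with $f^*$. So (\ref{lef}) gives
$$\#\Fix f^m=|\det(I-A^m)|\cdot|L_B(m)|,$$
where $L_B(m)$ is the alternating trace of $(f^m)^*$ on $B$. This trace is an integer, since the image of integral cohomology is an invariant lattice in $B$. By hypothesis $|L_B(m)|\le\dim B$.

By Theorem \ref{facts}(d), both factors are nonzero for large $m$, and $|\det(I-A^m)|/\beta^m$ lies between two positive constants. Thus $d>0$ and no eigenvalue of $A$ is a root of unity. Lemma \ref{rec}(a) gives $\mm(A)\le\beta$. Lemma \ref{rec}(b) then shows that $A$ has no eigenvalue of modulus one.

The group $G$ acts on $\RR^d$ by affine maps, with $\Gamma$ acting through $\rho$ and a chosen lift of $f$ acting as $A$. So Theorem \ref{franks} applies, and we let $\hh$ be any equivariant map. Two fixed points of $f^m$ have the same image under $h$ exactly when they have the same abelian class. By Theorem \ref{sieve},
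\begin{equation}\label{bounded}
n_m(b)\le C\dim B\qquad\text{for all $m$ and $b$.}
\end{equation}
By Lemmas \ref{light}(a) and \ref{gps}, $f$ has global product structure and $\tM\cong\RR^n$.

Next we show that $\rho$ is injective on $\Gamma$. Let $g\in G$ be an element of positive degree with a fixed point $p$. Suppose that $\gamma\in\Gamma\setminus\{1\}$ and $\rho(\gamma)=0$, and let $z$ be the point of $W^u(p)\cap W^s(\gamma p)$. Then $z\notin\Gamma p$, because no leaf contains two points of one $\Gamma$-orbit. In $\widehat M$ the image of $z$ is therefore a transverse homoclinic point of the image of $p$, for the map $\hat g$ induced by $g$.

By Smale's homoclinic theorem \cite{Sm}, the numbers $\#\Fix\hat g^j$ are unbounded. The map $\widehat M\to\RR^d$ induced by $\hh$ sends all these fixed points to $\hh(p)$. Hence no two of them differ by a deck transformation, and they project injectively into one fiber of $h$. This contradicts (\ref{bounded}). So $\Gamma\cong\ZZ^d$, and $d=n$ because $\tM$ is contractible.

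Now $\hh$ is equivariant for two proper cocompact actions of $\ZZ^n$. So points with the same image are at uniformly bounded distance. Suppose that $\hh(x)=\hh(y)$, and let $z$ be the point of $W^u(x)\cap W^s(y)$. Then $\hh(z)=\hh(x)$, so $d(\tilde f^jx,\tilde f^jz)$ is bounded for $j\ge0$. By Lemma \ref{gps}, $d^u(\tilde f^jx,\tilde f^jz)$ is bounded too, which forces $x=z$. Backward iteration gives $y=z$ in the same way.

Thus $h:M\to T^n$ is injective. By invariance of domain it is a homeomorphism, and so is $\hh$. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{main1}.}
If $E^u$ is orientable, apply Theorem \ref{main2} with $B=\QQ$. Otherwise choose a map $M\to T^n$ inducing an isomorphism on $H^1(\,\cdot\,;\ZZ)$. It induces an isomorphism on integral cohomology, and hence on cohomology mod $2$. So the orientation cover $M'$ of $E^u$ is pulled back from a double cover $T'$ of $T^n$.

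By the Gysin sequences of the two double covers and the five lemma, $M'\to T'$ is an isomorphism on cohomology mod $2$. Its mapping cone therefore has finite reduced homology groups, and $M'\to T'$ is an isomorphism on rational cohomology.

The map $f$ lifts to $M'$, and the proof of Theorem \ref{main2} applies to the lift. Since $H_1(M';\QQ)\cong H_1(M;\QQ)$, the action of $f$ on $H_1(M;\ZZ)=\ZZ^n$ is hyperbolic. Let $\hh:\tM\to\RR^n$ be given by Theorem \ref{franks} for $f$. It is also such a map for the lift of $f$ to $M'$, so it is a homeomorphism. As $\hh$ is $\Gamma$-equivariant, $\Gamma\to\ZZ^n$ is injective and $h$ is a conjugacy. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Corollary \ref{cor}.}
The cohomology of $M$ is free over $\bigwedge H^1$, and $B\cong H^*(F;\QQ)$. The indecomposables of $B$ have dimension at most one in each degree. Both $f^*$ and its inverse preserve a lattice, so $f^*$ acts on each such line by $\pm1$. Hence all its eigenvalues on $B$ are $\pm1$, and Theorem \ref{main2} applies. \hfill$\Box$

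\subsection{Connected sums}

Let $M=N_1\#\cdots\# N_k$ be as in Theorem \ref{main3}(a) or (b), and suppose that $f$ is an Anosov diffeomorphism of $M$, with orientable $E^u$ in case (b). An Anosov diffeomorphism with $u=1$ or $s=1$ exists only on a torus \cite{Fr2}, \cite{Ne}. So $u,s\ge2$ and $n\ge4$.

We have $\Gamma=\Gamma_1*\cdots*\Gamma_k$ with $\Gamma_i=\pi_1N_i$. The space $\tM$ is $(n-2)$-connected and has more than one end.

The groups $\Gamma_i$ are freely indecomposable and not cyclic. By the Kurosh theorem, automorphisms of $\Gamma$ permute their conjugacy classes. After passing to an iterate, there are lifts $t_i\in G$ of $f$ such that $t_i$ normalizes $\Gamma_i$.

If $k=2$ we may take $t_1=t_2=t$. Indeed $t_1\Gamma_2t_1^{-1}=c\Gamma_2c^{-1}$ generates $\Gamma$ together with $\Gamma_1$. By the normal form theorem $c\in\Gamma_1\Gamma_2$, so we can correct $t_1$ by an element of $\Gamma_1$.

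Put $G_i=\Gamma_i\rtimes\langle t_i\rangle$. After squaring $f$, we may assume that $o(t_i)=w(t_i)=1$ and that $t_i$ acts trivially on $H^n(\Gamma_i;\ZZ\Gamma_i)\cong\ZZ$. Then Poincar\'e duality for $N_i$ is $G_i$-equivariant, with orientation character $w|G_i$. In case (b), $o$ and $w$ are trivial.

Let $L_i(m;V)$ be the alternating trace of $t_i^m$ on $H_*(\Gamma_i;V)$. When $N_i$ is an infranilmanifold, $t_i$ induces an affine map $a_i$ with linear part $A_i$, and $L_i(m;V)$ is the twisted Lefschetz number of $a_i^m$.

\begin{lemma}\label{sum}
Let $V$ be a representation of $G^{(m)}$ with finite image. In case (b), assume that $\Gamma_2,\dots,\Gamma_k$ act trivially on $V$. Then
$$L(f^m;V)=\sum_{i=1}^kL_i(m;V)-\big(1+(-1)^n\big)\sum_{j=2}^k\tr(t_j^m|V).$$
\end{lemma}

\begin{proof}
For $q\le n-2$ we have $H_q(M;V)=H_q(\Gamma;V)$. For $q=0,1$, duality gives $H_{n-q}(M;V)=H^q(\Gamma;V\otimes w)$ and $H_{n-q}(\Gamma_i;V)=H^q(\Gamma_i;V\otimes w)$. For $q\ge2$ the inclusions give $H_q(\Gamma;V)=\bigoplus_iH_q(\Gamma_i;V)$. All these identifications respect the actions, so it remains to compare traces on $H_0$, $H_1$ and on $H^0$, $H^1$.

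In case (a), $t^m$ acts on the Mayer--Vietoris sequence
$$0\to\bigoplus_iH_1(\Gamma_i;V)\to H_1(\Gamma;V)\to V\to\bigoplus_iH_0(\Gamma_i;V)\to H_0(\Gamma;V)\to0 .$$
This gives the correction term $-\tr(t^m|V)$. The corresponding sequence in cohomology gives $-(-1)^n\tr(t^m|V)$.

In case (b), the Mayer--Vietoris sequence shows that $H_1(\Gamma;V)=\bigoplus_iH_1(\Gamma_i;V)$ and $H_0(\Gamma;V)=H_0(\Gamma_1;V)$. For $j\ge2$ we have $H_0(\Gamma_j;V)=V$, on which $t_j^m$ acts. The same holds in cohomology, and the formula follows.
\end{proof}

Let $\rho:G\to G_1$ be the retraction that kills $\Gamma_2,\dots,\Gamma_k$. If $N_1$ is an infranilmanifold, we regard $G_1$ as acting by affine maps on its universal cover.

\begin{lemma}\label{one}
Suppose that $N_1$ is an infranilmanifold and that no eigenvalue of $A_1$ is a root of unity. Let $F\subset\Fix a_1$ consist of the projections of the fixed points of $\rho(t_2),\dots,\rho(t_k)$. Then for each $m\ge1$ and each $b\in\Fix a_1^m\setminus F$, there is exactly one $x\in\Fix f^m$ such that $\rho(g_x)$ is $\Gamma_1$-conjugate to $g_b$.
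\end{lemma}

\begin{proof}
Let $\nu(b)$ be the number of such $x$. Let $U$ be a representation of $P=\Gamma_1\rtimes\langle t_1^m\rangle$ with finite image, and take $V=o\otimes\rho^*U$. For $j\ge2$ the group $\Gamma_j$ acts trivially on $\rho^*U$, so
$$L_j(m;V)=L_j(m;o)\,\tr(\rho(t_j)^m|U).$$
Now use Lemma \ref{sum}, formula (\ref{lef}), and the Lefschetz formula for $a_1^m$. We get
$$(-1)^u\sum_{b}\nu(b)\tr(g_b|U)=\sum_b\epsilon_b\tr(g_b|U)+\sum_{j=2}^kc_j\tr(\rho(t_j)^m|U),$$
where $b$ ranges over $\Fix a_1^m$, and $\epsilon_b=\pm1$ and $c_j$ do not depend on $U$.

Two lifts of $a_1^m$ that are conjugate in $P$ are conjugate by an element of $\Gamma_1$, since each of them commutes with itself and generates $P$ together with $\Gamma_1$. So the $g_b$ are pairwise non-conjugate in $P$. Each $\rho(t_j)^m$ is conjugate to some $g_b$ with $b\in F$.

The group $P$ is virtually polycyclic, and hence conjugacy separable \cite{Fo}. So the $g_b$ remain pairwise non-conjugate in some finite quotient of $P$. The characters of a finite group span its class functions, and we may compare coefficients. For $b\notin F$ we obtain $\nu(b)=\pm1$, that is, $\nu(b)=1$.
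\end{proof}

The same lemma holds for any infranil summand in place of $N_1$.

\begin{lemma}\label{hyp}
For some infranil summand $N_i$, the map $a_i$ is hyperbolic.
\end{lemma}

\begin{proof}
Suppose not. After passing to an iterate, each $A_i$ either has the eigenvalue $1$ or has no eigenvalue that is a root of unity. In the first case $\det(I-A_i^m)=0$ for all $m$. In the second case Lemma \ref{one}, inequality (\ref{lower}) and Lemma \ref{rec}(a) give $\mm(A_i)\le\beta$. These alternatives persist under further iteration. By Lemma \ref{rec}(b), there is a sequence $m\to\infty$ along which
\begin{equation}\label{small}
\det(I-A_i^m)=o(\beta^m)\quad\text{for every infranil summand.}
\end{equation}

In case (b), take $V$ trivial in Lemma \ref{sum}. Then $L_i(m;V)=\det(I-A_i^m)$, and (\ref{small}) gives $\#\Fix f^m=o(\beta^m)$ along the sequence. This contradicts Theorem \ref{facts}(d).

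In case (a), choose a characteristic subgroup $\Gamma'\subset\Gamma$ of finite index with two properties: $o$ is trivial on $\Gamma'$, and $\Gamma'\cap\Gamma_i$ consists of translations for each infranil summand. Let $f'$ be the map induced by $t$ on $\Gamma'\backslash\tM$. It is Anosov, has orientable unstable bundle, and has the same entropy as $f$. Before choosing the sequence in (\ref{small}), pass to an iterate for which $t$ acts trivially on $\Gamma/\Gamma'$ and Theorem \ref{facts} applies to $f'$.

Take $V=\CC[\Gamma/\Gamma']$, with $t$ acting trivially. Then $|L(f^m;V)|=\#\Fix f'^m$. As a representation of $G_i$, $V$ is a sum of copies of $\CC[\Gamma_i/(\Gamma'\cap\Gamma_i)]$. So for an infranil summand, $L_i(m;V)$ is a fixed multiple of $\det(I-A_i^m)$.

If ${\rm Out}(\Gamma_2)$ is finite, some element of $G_2$ of positive degree centralizes $\Gamma_2$. It acts on $H_*(\Gamma_2;V)$ through its action on $V$, which has finite order. So $L_2(m;V)$ is bounded.

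Lemma \ref{sum} and (\ref{small}) now give $\#\Fix f'^m=o(\beta^m)$ along a sequence, again contradicting Theorem \ref{facts}(d).
\end{proof}

\noindent{\bf Proof of Theorem \ref{main3}.}
Pass to an iterate to which Theorem \ref{facts} applies. By Lemma \ref{hyp} we may number the summands so that $a_1$ is hyperbolic. Theorem \ref{franks}, applied to the retraction $\rho$, gives a semiconjugacy $h:M\to N_1$. By Lemma \ref{one}, $n_m(b)=1$ for all $m\ge 1$ and all $b\in\Fix a_1^m\setminus F$.

Since $u,s\ge2$, Lemma \ref{light}(b) shows that $h$ is light. By Lemma \ref{gps}, $\tM$ is homeomorphic to $\RR^n$. But $\tM$ has more than one end, a contradiction. \hfill$\Box$

\end{document}
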